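\documentclass[10pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage[colorlinks=true,citecolor=blue]{hyperref}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\br}{\mathbf{r}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\rb}{\overline{\rho}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Der}{\operatorname{Der}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\rk}{\operatorname{rank}}
\newcommand{\Rl}{R^{\mathrm{loc}}}
\begin{document}

\title{Urban's conjecture in arbitrary slope\\ at almost all level raising primes}
\author{Claude}
\date{Autonomous unpublished manuscript}
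\maketitle

\begin{abstract}
Urban's conjecture on the dimensions of eigenvarieties is known for groups of defect at most one. We prove cases of arbitrarily large defect, for $\GL_n$ over CM fields. Fix a residual representation with large image. For all level raising primes $q$ outside a set of density zero, the conjecture holds at every $p$-generic point which is new at $q$, whatever its weight and slope. The main tool is a Bertini theorem which puts a global deformation space in general position with respect to all products of local analytic germs at once.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Background and results}

The ordinary families of Hida and the eigencurve of Coleman and Mazur have the same dimension as weight space. For groups without discrete series, cuspidal families are smaller. Hida predicted their dimension in the ordinary case, and regarded his prediction as a non-abelian Leopoldt conjecture \cite{Hi}. Urban extended it to finite slope \cite[Conjecture 5.7.3]{Ur}.

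We use the formulation of Hansen \cite{Ha12,Ha17}. Let $G/\Q$ be a reductive group split at $p$, with defect $l(G)$, and let $w:\mathscr{X}(K^p)\to\mathcal{W}_{K^p}$ be the eigenvariety of tame level $K^p$ built from overconvergent cohomology. As in \cite{Ha17}, the weights are required to be trivial on the central units of level $K^p$.

\textbf{Conjecture 1.1.} \emph{An irreducible component of $\mathscr{X}(K^p)$ through a cuspidal non-critical regular classical point has dimension $\dim\mathcal{W}_{K^p}-l(G)$.}

Newton proved that the dimension is at least this large. Hansen proved the conjecture for $l(G)\le1$, and the upper bound $\dim\mathcal{W}_{K^p}-1$ whenever $l(G)\geq1$ (\cite[Theorem 1.6, Proposition B.1]{Ha12}, \cite[Theorems 1.1.5, 1.1.6]{Ha17}). These remain the general results recorded in the recent article \cite{BGW}. Here we prove the sharp upper bound on large parts of eigenvarieties of high defect.

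Let $n\ge2$, and let $F$ be a CM field of degree $2d$ containing an imaginary quadratic field. Write $F^+$ for its real subfield and $c$ for a complex conjugation. Let $p\geq 2n+2$ be a prime which splits completely in $F$, and put
\[
G=\mathrm{Res}_{F/\Q}\GL_n,\qquad l=l(G)=(n-1)d.
\]
Fix a finite field $k$ of characteristic $p$, a finite set $S$ of finite places of $F$ containing those above $p$, and a representation
\[
\rb:\Gal(F_S/F)\to\GL_n(k)\quad\text{whose image contains }\SL_n(k).
\]
For $v\in S$ let $h_v=\dim H^0(F_v,\ad^0\rb)$. Put $r_v=h_v$ if $v\nmid p$, and $r_v=h_v+\frac{n(n+1)}{2}-1$ if $v|p$. We assume throughout that
\begin{equation}\label{star}
l>r_v\quad\text{for all }v\in S.
\end{equation}
This is automatic if $[F:\Q]>3n+4$.

We count primes in a subfield $E\subseteq F$, and treat two cases together.
\begin{description}
\item[(A)] $E=F$, with no further hypothesis.
\item[(B)] $E=F^+$. The set $S$ is stable under $c$ and consists of places split over $F^+$, and $\rb^c\simeq\rb^\vee\otimes\overline{\chi}$ for a $k^\times$-valued character $\overline\chi$.
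\end{description}
Put $f=[F:E]$. In both cases $\ad^0\rb$ extends uniquely to an action of $\Gal(F_S/E)$ by Lie algebra automorphisms. Let $q$ be a prime of $E$ away from $S$, inert in $F$ in case (B), with arithmetic Frobenius $g$. We also write $q$ for the prime of $F$ above it, but $\mathbf{N}q$ is always the norm from $E$. We call $q$ a \emph{level raising prime} if $\mathbf{N}q^f\not\equiv1\bmod p$, if $\mathbf{N}q^f$ is a simple root of the characteristic polynomial of $g^f$ on $\ad^0\rb$, and if $g$ acts on the corresponding line by $\mathbf{N}q$.

A tuple $(\delta_1,\dots,\delta_n)$ of characters of $\Q_p^\times$ is \emph{generic} if no $\delta_i/\delta_j$ with $i\ne j$ has the form $z^a$ or $z^a|z|$ with $a\in\Z$. A point $x$, with Galois representation $\rho_x$, is \emph{$p$-generic} if every triangulation of $\rho_x$ at a place above $p$ has generic parameter. For example, this holds if $\rho_x$ is crystalline and no ratio of two Frobenius eigenvalues is $1$ or $p$.

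\textbf{Theorem 1.2.} \emph{Suppose $\rb$ is decomposed generic in the sense of Caraiani and Scholze. There is a set $\mathcal{E}$ of primes of $E$, of natural density zero, with the following property. Let $q\notin\mathcal{E}$ be a level raising prime, let $K^p$ be any tame level, and let $x\in\mathscr{X}(K^p)$ be a $p$-generic point such that $\rho_x$ lifts $\rb$ and is ramified at $q$.}

\emph{i. Every irreducible component through $x$ whose Galois representations are unramified outside $S\cup\{q\}$ has dimension at most $\dim\mathcal{W}_{K^p}-l(G)$.}

\emph{ii. If $x$ is a non-critical regular classical point, whose automorphic representation is unramified outside $S\cup\{q\}$, then every irreducible component through $x$ has dimension exactly $\dim\mathcal{W}_{K^p}-l(G)$.}

The set $\mathcal{E}$ is independent of the weight and the slope of $x$. Even in case (B), neither $x$ nor the components are assumed conjugate self-dual. The reason for including case (B) is that it comes with a supply of classical points.

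\textbf{Proposition 1.3.} \emph{In case (B), suppose $F/F^+$ is unramified at all finite places. Suppose $\rb$ comes from a regular algebraic conjugate self-dual cuspidal representation which is unramified outside $S$ and above $p$, and whose Galois representation is potentially diagonalizable above $p$. Then for each level raising prime $q$, some $\mathscr{X}(K^p)$ has infinitely many points satisfying all the hypotheses on $x$ in Theorem 1.2.ii. If $n\ge3$, the level raising primes have positive density.}

In \S4 we also give examples with $n=2$ and unbounded defect, in which no lift of $\rb$ is ordinary.

\subsection{Trianguline families}

Let $\mathfrak{X}_q$ be the rigid space of deformations of $\rb$ which are unramified outside $S\cup\{q\}$ and whose determinant is the Teichm\"uller lift of $\det\rb$. In case (B), twisted conjugate duality defines an involution $\theta$ of $\mathfrak{X}_q$. Theorem 1.2 is deduced from the following statement, whose proof uses no automorphic forms.

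\textbf{Theorem 1.4.} \emph{The following holds for all level raising primes $q$ outside a set of density zero. Let $Y$ be a smooth affinoid immersed in $\mathfrak{X}_q$. Suppose each point of $Y$ is ramified at $q$, has a triangulation with generic parameter at every $v|p$, and in case (B) is not fixed by $\theta$. Then $\dim Y\le l$.}

Let us indicate the difficulty. The part of $\mathfrak{X}_q$ which is ramified at $q$ satisfies equations of the shape
\[
\br(x)=t\,\Phi'(x)+O(t^2),\qquad \Phi''(x)=O(t).
\]
Here $\br=0$ defines the deformations unramified at $q$, and $t$ measures the ramification. We show that the leading terms $(\Phi',\Phi'')$ equidistribute as $q$ varies. The higher terms are unknown. Moreover, the trianguline locus is not Zariski closed and has infinitely many sheets. An exceptional set of density zero for each sheet would be useless, since the union of these sets could contain every prime.

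We therefore forget everything about the trianguline condition except that it is a \emph{product} over $v$ of conditions of dimension at most $r_v$. Jets of order $J$ of arbitrary such conditions depend on $O(J^{\max r_v})$ parameters. An intersection of excess dimension imposes a number of equations of order $J^l$. By (\ref{star}), the jets which allow any excess intersection have arbitrarily large codimension. This survives taking a Zariski closure and then setting $t=p=0$, where the unknown terms disappear.

\subsection{The relation to earlier work}

Hansen and Thorne \cite{HT} relate Conjecture 1.1 to $p$-adic regulators, and \cite{BGW} derives consequences for $\mathcal{L}$-invariants. Khare and Thorne \cite{KT} study the ordinary case and its relation to Leopoldt's conjecture. We neither use nor obtain any case of the latter.

The idea of controlling a deformation problem by Chebotarev conditions on level raising primes is Ramakrishna's \cite{Ra}. The presentation in \S2.2 refines Kisin's \cite{Ki}, and Lemma 2.1.1 follows an argument of Boston \cite{Bo}. Counting jets to rule out an overdetermined problem is a classical device in singularity theory, and the use of Haar measure is in the spirit of Poonen's Bertini theorem \cite{Po}. To pass from Theorem 1.4 to Theorem 1.2 we rely on McDonald's theorem \cite{Mc} that the Galois representations on eigenvarieties over CM fields are trianguline.

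We do not prove Conjecture 1.1 in full. In particular, we cannot show that $\mathcal{E}$ is empty, and the method says nothing about components which are unramified at $q$.

\subsection*{Notation and terminology}

We put $\cO=W(k)$, $\Gamma=\Gal(F_S/F)$, $\Gamma^+=\Gal(F_S/E)$ and $\Delta=\Gamma^+/\Gamma$. The cyclotomic character is $\varepsilon$, and $G_v$ is the absolute Galois group of $F_v$. Unless stated otherwise, lifts of $\rb$ have Teichm\"uller determinant. A morphism of rigid spaces is an \emph{immersion} if it is injective on tangent spaces, and its \emph{rank} is the rank of its differential. Since $|\Delta|\le2$ and $p$ is odd, invariant elements lift to invariant elements along equivariant surjections. We use this without comment.

\section{Background material}

\subsection{Deformation rings}

Let $(R,\fm)$ be the universal deformation ring of $\rb$ as a representation of $\Gamma$, and let $R_q$ be the analogous ring with ramification allowed at $q$. Their versions $R^\square$, $R_q^\square$ with frames at $S$ are power series rings over them in $j=n^2|S|-1$ variables. For $v\in S$, let $R_v^\square$ be the local lifting ring and $R_v$ the hull of the local deformation functor. Then $R_v^\square$ is a power series ring over $R_v$ in $n^2-1-h_v$ variables, and the universal lift is conjugate to the versal one. Put $\Rl=\widehat\bigotimes_{v\in S}R_v^\square$.

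In case (B), write $\rb(c\sigma c)=\overline\chi(\sigma)A\,{}^t\rb(\sigma)^{-1}A^{-1}$. As $\rb$ is absolutely irreducible and has no self-twist, we have $\overline\chi^c=\overline\chi$ and ${}^tA=\pm A$. Lift $A$ to $\cO$ with the same symmetry, let $\chi$ be the Teichm\"uller lift of $\overline\chi$, and put
\[
\kappa(x)=A\,{}^tx^{-1}A^{-1},\qquad\rho^\theta(\sigma)=\chi(\sigma)\kappa(\rho(c\sigma c)).
\]
Choose the decomposition groups at $v$ and $v^c$ to be conjugate under $c$, and send a frame $(\alpha_v)$ to $(\kappa(\alpha_{v^c}))$. This defines compatible involutions $\theta$, that is, actions of $\Delta$, on $\Rl$ and on the four global rings. The representatives of a universal deformation form a torsor under a pro-$p$ group. So we may choose the universal representations $\rho$ over $R$ and $R_q$ compatibly, with $\theta\circ\rho=\rho^\theta$.

Let $M=\mathfrak{sl}_n(R)$ with the action $\Ad\rho$. In case (B) we let $c$ act by $\theta\circ d\kappa$. In both cases $\Gamma^+$ then acts semilinearly on the Lie algebra $M$.

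\textbf{Lemma 2.1.1.} \emph{The ring generated by $\Ad\SL_n(R)$ is $\End_R(M)$, and likewise with $k$ in place of $R$. Moreover $\SL_n(R)\subseteq\rho(\Gamma\cap\ker\varepsilon)$.}

\emph{Proof.} For an off-diagonal elementary matrix $e$ and $a\in R$, we have $\Ad(1+ae)-\Ad(1-ae)=2a\ad e$. These matrices generate the absolutely simple Lie algebra $\mathfrak{sl}_n(k)$. The first claim follows from Burnside's theorem and Nakayama's lemma.

Consequently the $i$th graded piece of $\rho(\Gamma)$ for the congruence filtration is $\mathfrak{sl}_n(k)\otimes V_i$, for a subspace $V_i\subseteq\fm^i/\fm^{i+1}$. Commutators give $V_1V_i\subseteq V_{i+1}$. Suppose $V_1\ne\fm/\fm^2$. Then over some length two quotient of $R$, the representation $\rho$ factors through $\rb(\Gamma)$. This quotient is not $W_2(k)$, since a transvection has no lift of order $p$. It is not $k[\epsilon]$ either, since $H^1(\SL_n(k),\mathfrak{sl}_n(k))=0$ for $p\geq7$, $p\nmid n$ \cite{CPS}. Hence every $V_i$ is full, and $\rho(\Gamma)\supseteq\SL_n(R)$. Finally, $\SL_n(R)$ is perfect. $\square$

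\subsection{Obstructions}

Let $H_c^*$ be the cohomology of the fibre of $\mathbf{R}\Gamma(\Gamma,-)\to\bigoplus_{v\in S}\mathbf{R}\Gamma(G_v,-)$. Let $L$ be an $R$-module of finite length. By Poitou--Tate duality and the Euler characteristic formulas, $H_c^i(M\otimes L)$ vanishes for $i\ne1,2$, and
\begin{equation}\label{euler}
\operatorname{length}H_c^2(M\otimes L)-\operatorname{length}H_c^1(M\otimes L)=d(n^2-1)\operatorname{length}L.
\end{equation}
In particular $H^2_c(M\otimes-)$ is right exact. So there is a finite $R$-module $H$, with a semilinear action of $\Delta$, such that
\begin{equation}\label{dual}
H_c^2(M\otimes L)=H\otimes_RL,\qquad H^1(\Gamma,\Hom_R(M,L)(1))=\Hom_R(H,L).
\end{equation}
The second equality is the dual of the first. Both extend to finitely generated $L$ by passing to the limit. The class corresponding to the identity of $H$ is $\Delta$-invariant, because duality is functorial. It is therefore represented by the restriction of a continuous cocycle
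\[
\xi:\Gamma^+\to\Hom_R(M,H)(1).
\]

Let $A$ be a complete Noetherian local $\Rl$-algebra with residue field $k$, with local lifts $\rho_v$. Let $\mathfrak{a}\subset A$ be a square-zero ideal, and let $R^\square\to A/\mathfrak{a}$ be an $\Rl$-algebra map. Lift the frames to $\alpha_v$ over $A$, and lift the representation to a continuous function $\widetilde\rho$ on $\Gamma$ with the right determinant and $\widetilde\rho(1)=1$. The cochains
\[
\widetilde\rho(\sigma)\widetilde\rho(\sigma')\widetilde\rho(\sigma\sigma')^{-1}-1,\qquad
\widetilde\rho(\sigma)\alpha_v\rho_v(\sigma)^{-1}\alpha_v^{-1}-1
\]
define the \emph{obstruction class} in $H\otimes_R\mathfrak{a}$. It is functorial, and it vanishes exactly when the map lifts to an $\Rl$-algebra map $R^\square\to A$.

\textbf{Proposition 2.2.1.} \emph{There are an $\cO[\Delta]$-lattice $W_0$, equivariant surjections}
\[
e:W_0\otimes R\to H,\qquad P=\Rl[[x_1,\dots,x_s]]\to R^\square,
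\]
\emph{with $\Delta$ acting on the $x_i$ by signs, and an element $\br_0\in(W_0\otimes P)^\Delta$ whose coordinates generate $I=\ker(P\to R^\square)$, with the following properties.}

\emph{i. If $u:P\to A$ is an $\Rl$-algebra map with $u(I)\subseteq\mathfrak{a}$, the obstruction class of the induced map $R^\square\to A/\mathfrak{a}$ is $e(u(\br_0))$.}

\emph{ii. For every finite $R^\square$-module $L$, evaluation at $\br_0$ gives an exact sequence}
\[
\Der_{\Rl}(P,L)\to W_0\otimes L\to H\otimes_RL\to0.
\]

\emph{iii. We have $s-\rk W_0=|S|-1-d(n^2-1)$.}

\emph{Proof.} Choose $W_0$ and $P$ minimal. The obstruction class for $P/I^2\to R^\square$ is $\Delta$-invariant. Lift it to $\br_0\in(W_0\otimes I)^\Delta$. Then i holds by functoriality. By i, the surjection $P/(\fm_PI,\br_0)\to R^\square$ has a section. This section is surjective because $P$ is minimal. Hence $\br_0$ generates $I$.

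Applying i to trivial square-zero extensions shows that the sequence in ii is a complex. The kernel of its first map is
\[
\Der_{\Rl}(R^\square,L)=H_c^1(M\otimes L)\oplus L^{|S|-1},
\]
where the last summand comes from scalar frames. For $L=k$ the first map is zero, so (\ref{euler}) gives iii. For any $L$ of finite length, iii and (\ref{euler}) now show that the cokernel of the first map has the same length as $H\otimes L$. This proves ii for such $L$, and the general case follows by passing to the limit. $\square$

\textbf{Lemma 2.2.2.} \emph{Suppose $R^\square\to A/\mathfrak{a}$ is induced by an $\Rl$-algebra map $R_q^\square\to A$, with representation $\rho_A$. Let $\varphi\in\Gamma$ be a Frobenius element at $q$. Let $\tau$ generate the corresponding pro-$p$ tame inertia, compatibly with the chosen basis of $\Z_p(1)$, and put $X=\rho_A(\tau)-1\in M\otimes\mathfrak{a}$. Then the obstruction class is $\pm\xi(\varphi)(X)$, with a universal sign.}

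\emph{Proof.} We may assume $A$ is Artinian. Write $\widetilde\rho=(1+\beta)\rho_A$. The obstruction class is represented by $(d\beta,(\beta|_{G_v})_v)$. Let $\eta$ be a $1$-cocycle on $\Gamma$ with values in the Tate dual of $M\otimes\mathfrak{a}$, and write $d\beta\cup\eta=d\zeta$ for a $2$-cochain $\zeta$ on $\Gamma$. Up to sign, the pairing of the obstruction class with $\eta$ is
\[
\sum_{v\in S}\mathrm{inv}_v(\beta\cup\eta-\zeta)=-\mathrm{inv}_q(\beta\cup\eta-\zeta).
\]
On $G_q$, the cochain $\beta$ is the sum of an unramified cochain and a cocycle taking the value $-X$ at $\tau$. Unramified $2$-cocycles have invariant zero, so the tame local pairing gives $\pm\eta(\varphi)(X)$. By (\ref{dual}) every class $\eta$ is a specialization of $\xi$, and the lemma follows. $\square$

\subsection{Galois representations on eigenvarieties}

Only finitely many residual eigenpackets occur in tame level $K^p$, and the Hecke operators are power-bounded. So the points whose eigenpacket reduces to that of $\rb$ form a union $\mathscr{X}_{\rb}$ of connected components of $\mathscr{X}(K^p)_{\cO[1/p]}$.

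\textbf{Proposition 2.3.1 (McDonald).} \emph{Suppose $\rb$ is decomposed generic. Each $y\in\mathscr{X}_{\rb}$ has an associated lift $\rho_y$ of $\rb$, with unrestricted determinant, unramified outside a finite set independent of $y$. For $v|p$ there is an $n$-tuple $\delta_{y,v}$ of characters of $\Q_p^\times$, analytic in $y$, whose restriction to $\Z_p^\times$ is the weight of $y$ at $v$ up to a fixed normalization. The Sen weights of $\rho_y|_{G_v}$ are the weights of $\delta_{y,v}$, and $\rho_y|_{G_v}$ has a triangulation whose parameter is $\delta_{y,v}$ times a tuple of algebraic characters.}

\emph{Proof.} This is \cite[Theorem 1.1]{Mc} for the eigenvarieties of Fu \cite{Fu}, with $\delta_{y,v}$ the normalized character by which the torus acts. Its hypotheses are that $p$ splits in an imaginary quadratic subfield of $F$, and that $\rb$ is absolutely irreducible and decomposed generic. The conclusion is stable under duals and cyclotomic twists. It therefore suffices to find the eigenpacket of $y$, up to contragredient, on one of Fu's eigenvarieties. We may shrink $K^p$. We may also use the locally symmetric spaces of \cite{Mc}, which are torus bundles over those of \cite{Ha17}, since the Leray spectral sequence shows that no eigenpacket is lost.

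Let $\mathrm{Iw}$ be the Iwahori subgroup, $TN$ the Borel subgroup, and $\mathcal{C}$ the space of locally analytic functions on $\mathrm{Iw}/N(\Z_p)$. Take the $N(\Z_p)$-invariant locally analytic vectors in the Borel--Serre complex which computes completed cohomology. The result is the complex $C^\bullet(K^p,\mathcal{C})$. Fu's eigenvarieties are the supports of the coherent sheaves dual to the cohomology of its finite slope part.

Let $\lambda=w(y)$, and let $\mathcal{A}_\lambda$, $\mathcal{D}_\lambda$ be the modules of locally analytic functions and distributions of weight $\lambda$. Choose a basis $(\gamma_i)$ of the pro-$p$ part of $T(\Z_p)$. The Koszul complex of the operators $\gamma_i-\lambda(\gamma_i)$, on the summand of $\mathcal{C}$ where the torsion of $T(\Z_p)$ acts by $\lambda$, is a resolution of $\mathcal{A}_\lambda$ compatible with the Hecke operators. So a finite slope eigenpacket which lies outside these supports cannot occur in $H^*(K^p,\mathcal{A}_\lambda)$.

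Boundary cohomology vanishes at every level after localization at the irreducible $\rb$ \cite{NT}. Hence $y$ occurs in $H_c^*(K^p,\mathcal{D}_\lambda)$. By universal coefficients \cite[Theorem 1.1]{Ha12} it occurs in the Borel--Moore homology of $\mathcal{A}_\lambda$. By Poincar\'e duality its contragredient occurs in $H^*(K^p,\mathcal{A}_\lambda)$. $\square$

The next lemma is all we shall use about trianguline representations.

\textbf{Lemma 2.3.2.} \emph{Let $v\in S$, and let $Y\to(\mathrm{Spf}\,R_v)^{\mathrm{rig}}$ be a morphism from a smooth affinoid. If $v|p$, suppose each point of $Y$ has a triangulation with generic parameter. Then the morphism has rank at most $r_v$.}

\emph{Proof.} For $v\nmid p$, the ring $R_v^\square[1/p]$ has dimension $n^2-1$ \cite[Theorem 3.3.2]{BG}. So $R_v[1/p]$ has dimension $h_v$, and Proposition A.3 applies.

For $v|p$, restore the framing variables and twist by the two-dimensional space of residually trivial characters of $G_v$. This gives a morphism to the space of all lifts, and increases the rank by $(n^2-1-h_v)+2$. Its image lies in the image of the trianguline variety, which has dimension $n^2+n(n+1)/2$ \cite[Th\'eor\`eme 2.6]{BHS}. Again Proposition A.3 gives the result. $\square$

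\section{Proofs of the main results}

\subsection{A Bertini theorem for products}

This subsection involves no arithmetic. Let $\bP=\cO[[x_1,\dots,x_m]]$, with a linear action of $\Delta$. Divide the variables into a block of size $m_0$ and blocks of size $m_v$ for $v\in S$, and let $\mathrm{pr}_v$ be the projection to the block $v$. Let $W'$ be an $\cO[\Delta]$-lattice, put $W=W'\oplus\cO$, and fix $\br\in(W'\otimes\bP)^\Delta$. Let $l$ and $r_v$ be integers such that
\begin{equation}\label{num}
l>r_v\ge0\ \text{ for all }v,\qquad l+\rk W'\ge m_0+\sum_vr_v.
\end{equation}
Let $t$ be a further variable, fixed by $\Delta$.

\textbf{Theorem 3.1.1.} \emph{There is an open subset $\mathcal{U}\subseteq(W\otimes\bP)^\Delta$ of full Haar measure with the following property. Let $\Psi=(\Psi',\Psi'')\in(W\otimes\bP[[t]])^\Delta$ satisfy $\Psi|_{t=0}\in\mathcal{U}$. Let $Y$ be a smooth affinoid immersed in the open unit polydisc with coordinates $(x,t)$. Suppose that on $Y$}
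\[
\br=t\Psi',\qquad\Psi''=0,\qquad t\ne0,
\]
\emph{that each $\mathrm{pr}_v$ has rank at most $r_v$ on $Y$, and that each point of $Y$ has trivial stabilizer in $\Delta$. Then $\dim Y\le l$.}

\emph{Proof.} We may lower $r_v$ so that $r_v\le m_v$.

\paragraph*{Step One: degenerate jets.}
By a $J$-jet we mean a Taylor expansion modulo terms of degree $\ge J$. Let $N_a=\binom{J-1+a}{a}$ be the dimension of the space of $J$-jets of functions of $a$ variables. Work over $\overline{\Q}_p$. Call the $J$-jet at $0$ of a map $\mathbf{A}^m\to W$ \emph{degenerate} if it restricts to zero on a smooth formal germ $Y'$ of dimension $l$ with
\[
Y'\subseteq\mathbf{A}^{m_0}\times\prod_vT_v,
\]
for some smooth formal germs $T_v\subseteq\mathbf{A}^{m_v}$ of dimension $r_v$.

Each $T_v$ is a graph over one of finitely many coordinate subspaces, so its $J$-jet depends on at most $m_vN_{r_v}$ parameters. Given the $T_v$, the $J$-jet of $Y'$ likewise depends on at most $(m_0+\sum r_v-l)N_l$ parameters. Vanishing on $Y'$ imposes $(\rk W'+1)N_l$ independent linear conditions. By (\ref{num}), the degenerate jets lie in a closed subvariety $\mathcal{Z}$, defined over $\cO[1/p]$, of codimension at least
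\[
N_l-\sum_vm_vN_{r_v}.
\]
This tends to infinity with $J$, since $l>r_v$. Fix $J$ for which it is at least $m+2$.

\paragraph*{Step Two: moving the base point.}
Make a linear change of coordinates so that $\Delta$ acts on each $x_i$ by a sign. Let $\mathcal{P}$ be the $\cO$-module of equivariant $W$-valued polynomials of degree $<2J$ in each variable. It is free, say with basis $p_1,\dots,p_b$, and we also regard it as an affine space.

Introduce variables $y_1,\dots,y_m$. Weierstrass division by the invariant polynomials $(x_i^2-y_i^2)^J$ defines a continuous $\cO$-linear remainder map
\[
\mathbf{j}:(W\otimes\bP)^\Delta\to\mathcal{P}\otimes\cO[[y]].
\]
At a point $y$, the polynomial $(\mathbf{j}\Phi)(y)$ has the same $J$-jet at $x=y$ as $\Phi$.

If $y$ is a field-valued point with trivial stabilizer, then every $J$-jet at $y$ is the jet of an element of $\mathcal{P}$ over that field. Indeed, choose a polynomial with the given jet at $y$ and with zero jet at the other point of the orbit, if there is one. Then sum over $\Delta$ and take the remainder.

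\paragraph*{Step Three: passing to the closure.}
Let $\mathcal{B}\subseteq\Spec\cO[[y]][t]\times\mathcal{P}$ be the constructible set of points $(y,t,(\phi',\phi''))$ satisfying the following conditions: $pt\ne0$, the stabilizer of $y$ is trivial, and the $J$-jet at $y$ of
\[
\big((\mathbf{j}\br)(y)-t\phi',\ \phi''\big),
\]
translated to the origin, lies in $\mathcal{Z}$. By Steps One and Two, each fibre of $\mathcal{B}$ over $\Spec\cO[[y]][t]$ has dimension at most $b-m-2$. In terms of the dimension function $\delta$ of Appendix A, the base has dimension $m+2$. So the Zariski closure $\overline{\mathcal{B}}$ satisfies $\delta(\overline{\mathcal{B}})\le b$. Put
\[
C=\overline{\mathcal{B}}\cap\{t=p=0\}\subseteq\Spec k[[y]]\times\mathcal{P}.
\]
Let $\mathcal{U}$ be the set of $\Phi$ for which the section $\mathbf{j}\Phi$ misses $C$ over the punctured spectrum of $k[[y]]$. This set is open, by Proposition A.2 applied to the pullbacks of the equations of $C$.

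\paragraph*{Step Four: $\mathcal{U}$ has full measure.}
Let $Q\ge J$ be a power of $p$, and put $\Lambda=\cO[[x_1^{2Q},\dots,x_m^{2Q}]]$. Modulo $p$, the polynomial $(x_i^2-y_i^2)^J$ divides $x_i^{2Q}-y_i^{2Q}$. So for $\lambda_1,\dots,\lambda_b\in\Lambda$,
\[
\mathbf{j}\Big(\Phi+\sum\lambda_ip_i\Big)\equiv\mathbf{j}\Phi+\sum\lambda_i(y)p_i\pmod p.
\]
Fix $\Phi$, and let $z_1,\dots,z_b$ be the coordinates on $\mathcal{P}$ centred at $\mathbf{j}\Phi$. Let $C_0$ be the part of $C$ over the punctured spectrum, and put $C_i=C_{i-1}\cap\{z_i=\lambda_i(y)\}$.

Consider one of the finitely many generic points of $C_{i-1}$, lying over a prime $\mathfrak{p}\subset k[[y]]$. The $\lambda_i$ for which $z_i-\lambda_i(y)$ vanishes there form at most one coset of the kernel of $\Lambda\to k[[y]]/\mathfrak{p}$. This kernel is closed, and it has infinite index because $\mathfrak{p}$ is not maximal. Hence $\delta(C_i)\le\delta(C_{i-1})-1$ for almost all $\lambda_i$, by Proposition A.1. After $b$ such steps $\delta(C_b)\le0$. Every point over the punctured spectrum has $\delta\ge1$, so $C_b$ is empty.

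By Fubini's theorem, $\Phi+\sum\lambda_ip_i\in\mathcal{U}$ for almost all $(\lambda_i)\in\Lambda^b$. Integrating over $\Phi$ shows that $\mathcal{U}$ has full measure.

\paragraph*{Step Five: conclusion.}
Apply $\mathbf{j}$ to the coefficients of $\Psi$. We obtain a morphism $\Spec\cO[[y,t]]\to\Spec\cO[[y]][t]\times\mathcal{P}$. Let $V$ be the preimage of $\overline{\mathcal{B}}$. As $\Psi|_{t=0}\in\mathcal{U}$, the closed set $V\cap\{t=p=0\}$ is at most the closed point. So $\dim V\le2$, and the rigid generic fibre of $V$ has dimension at most one.

Suppose $\dim Y\ge l+1\ge2$. Shrinking $Y$, we may assume it misses $V$. Some fibre $\{t=t_0\}$ of $Y$ contains a smooth affinoid $Y'$ of dimension $l$. Choose a point $y_0\in Y'$ near which every $\mathrm{pr}_v|_{Y'}$ has constant rank. By the constant rank theorem, $\mathrm{pr}_v$ maps the formal germ of $Y'$ at $y_0$ into a smooth germ of dimension $r_v$. The function $(\br-t_0\Psi'(x,t_0),\Psi''(x,t_0))$ vanishes on $Y'$, so its $J$-jet at $y_0$ is degenerate. Thus $(y_0,t_0)\in V$, a contradiction. $\square$

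\subsection{Equidistribution}

Let $\Omega\subset\Gamma^+$ be the set of elements $g$ which map to a generator of $\Delta$ and satisfy the conditions defining a level raising prime, with $\varepsilon(g)$ in place of $\mathbf{N}q$. It is open, closed and stable under conjugation. We may assume it is nonempty.

Let $g\in\Omega$. By Hensel's lemma, the residual eigenline of $g^f$ with eigenvalue $\varepsilon(g)^f$ lifts uniquely to an eigenline $L_g\subset M$. It has a $g^f$-stable complement on which $g^f-\varepsilon(g)^f$ is invertible. By uniqueness, $g$ preserves $L_g$ and the eigenvalue lies in $R^\Delta$. Let $\mu_g\in R^\Delta$ be the $f$th root of this eigenvalue which is congruent to $\varepsilon(g)$. Then $\mu_g^{-1}g$ is an automorphism of $L_g$ of order dividing $f$, trivial modulo $\fm$. Averaging gives a generator $N_g$ of $L_g$ with
\[
gN_g=\mu_gN_g.
\]

Let $\mathcal{K}\subset\Gamma$ be the common kernel of $\Ad\rho$ and $\varepsilon$, which is normal in $\Gamma^+$. We choose $N_g$ to be a continuous function of $g\mathcal{K}$, by projecting and averaging a locally constant choice of vector. Put
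\[
\sigma_g=\sum_{\vartheta\in\Delta}\vartheta\big(\xi(g)(N_g)\big)\in H^\Delta,\qquad a_g=\mu_g-\varepsilon(g)\in\fm^\Delta.
\]
In case (B) we have $\xi(g^2)=\xi(g)+g\xi(g)$ and $(g\xi(g))(N_g)=\varepsilon(g)\mu_g^{-1}\theta(\xi(g)(N_g))$. So in both cases
\begin{equation}\label{sigma}
\xi(g^f)(N_g)\equiv\sigma_g\pmod{a_gH}.
\end{equation}

\textbf{Proposition 3.2.1.} \emph{The continuous map $g\mapsto(\sigma_g,a_g)$ takes the normalized Haar measure on $\Omega$ to the Haar measure on $H^\Delta\times\fm^\Delta$.}

\emph{Proof.} We first treat $a_g$. The matrix $\rb(g^f)$ has a unique ordered pair of eigenvalues with ratio $\varepsilon(g)^f$. Both are simple, and by uniqueness they lie in $k$. Let $e_1,e_2$ be the corresponding rank one spectral idempotents of $\rho(g^f)$, so that $L_g=e_1Me_2$. For $u\in1+\fm^\Delta$ put
\[
T_g(u)=ue_1+u^{-1}e_2+(1-e_1-e_2)\in\SL_n(R).
\]
By Lemma 2.1.1, this defines an element of $\Gamma/\mathcal{K}$ on which $\varepsilon$ is trivial.

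This element commutes with $g$. That is clear in case (A). In case (B), $g$ preserves $e_1Me_2$ and $e_2Me_1$, so it fixes the coroot $e_1-e_2$. The action of $g$ on $M$ is minus a semilinear anti-automorphism of $M_n(R)$, which must then exchange $e_1$ and $e_2$. Its action on $\SL_n(R)$ is this anti-automorphism followed by inversion, and so it fixes $T_g(u)$.

It follows that $g\mapsto T_g(u)g$ preserves $e_1,e_2$, and defines an action of $1+\fm^\Delta$ on $\Omega/\mathcal{K}$. This action descends to permutations of the finite sets obtained by reducing $\Ad\rho$ modulo $\fm^i$ and $\varepsilon$ modulo $p^i$. So it preserves Haar measure. It fixes $\varepsilon(g)$ and multiplies $\mu_g$ by $u^2$. Hence $a_g$ is uniformly distributed in $\fm^\Delta$.

For $h\in\mathcal{K}$ we have $a_{hg}=a_g$ and $\sigma_{hg}-\sigma_g=\sum_\vartheta\vartheta(\xi(h)(N_g))$. It now suffices to show that the homomorphism $\xi:\mathcal{K}\to\Hom_R(M,H)$ is onto. Its image is stable under $\Gamma$. By Lemma 2.1.1, the image is therefore $\Hom_R(M,H')$ for a submodule $H'\subseteq H$. So $\xi|_\Gamma$ modulo $H'$ is inflated from $\Gamma/\mathcal{K}$.

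The projective image of $\rb$ has abelianization of order at most $n<p-1=[F(\zeta_p):F]$. Thus some element of $\Gamma$ acts trivially on $\ad^0\rb$ and nontrivially on $\zeta_p$. Its prime-to-$p$ part is central in $\Gamma/\mathcal{K}$, and acts on $\Hom_R(M,H/H')(1)$ by a nontrivial $(p-1)$st root of unity. The inflated class therefore vanishes. By (\ref{dual}), the projection $H\to H/H'$ is zero. $\square$

\subsection{Equations for the ramified deformations}

We now specify the data of \S3.1. For each $v\in S$, write $R_v$ as a quotient of a power series ring over $\cO$, whose variables form the block $v$. In case (B), the choices at $v^c$ are obtained from those at $v$ by applying $\theta$. The remaining block consists of the variables of $R_v^\square$ over $R_v$ and of $P$ over $\Rl$. This gives an equivariant surjection $\bP\to P$, with $m_0=s+\sum_v(n^2-1-h_v)$.

Choose an $\cO[\Delta]$-lattice $W_1$ of rank $j$, and $\br_1\in(W_1\otimes\bP)^\Delta$ whose coordinates map to power series variables for $R^\square$ over $R$. Lift $\br_0$ to $\bP$, and put $W'=W_0\oplus W_1$ and $\br=(\br_0,\br_1)$. By Proposition 2.2.1.iii,
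\[
m_0+\sum_vr_v=s+|S|(n^2-1)+d(n^2+n-2)=\rk W'+l.
\]
So (\ref{num}) holds. Using $\bP\to R^\square/(\br_1)=R$, we get a continuous surjection
\[
\pi:(W\otimes\bP)^\Delta\to H^\Delta\times R^\Delta,\qquad(\Phi_0,\Phi_1,\Phi'')\mapsto(e(\Phi_0),\Phi'').
\]

\textbf{Proposition 3.3.1.} \emph{Let $q$ be a level raising prime with Frobenius element $g\in\Omega$. Then $\ker(R_q\to R)$ has a $\Delta$-invariant generator $\nu$ with the following property. Let $B$ be the quotient of $R_q$ by its $\nu$-power torsion, and assume $B\ne0$. For every $\Phi$ with $\pi(\Phi)=(\sigma_g,a_g)$, there are an element $\Psi\in(W\otimes\bP[[t]])^\Delta$ with $\Psi|_{t=0}=\Phi$ and an equivariant surjection}
\[
\bP[[t]]/(\br-t\Psi',\Psi'')\to B,\qquad t\mapsto\nu.
\]
\emph{On the block $v$, this surjection factors through a map $R_v\to B$ which classifies a conjugate of $\rho|_{G_v}$.}

\emph{Proof.} The kernel $\mathfrak{a}$ is generated by the entries of $\rho(\tau)-1$, with $\tau$ as in Lemma 2.2.2. Let $X$ be the image of this matrix in $M\otimes\mathfrak{a}/\mathfrak{a}^2$. The tame relation gives $gX=\varepsilon(g)X$. Hence $g^fX=\varepsilon(g)^fX$, so $X=N_g\otimes\nu$ for some $\nu$. By Nakayama's lemma $\mathfrak{a}=(\nu)$. Moreover
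\[
\mu_g\,g(\nu)\equiv\varepsilon(g)\nu\pmod{\mathfrak{a}^2}.
\]
In case (B), apply $\theta$ and subtract. This gives $(\mu_g+\varepsilon(g))(\theta\nu-\nu)\in\mathfrak{a}^2$, and the first factor is a unit. So we may take $\nu$ invariant. Then $a_g\nu\in\mathfrak{a}^2$. As $\nu$ is not a zero divisor in $B$, the element $a_g$ vanishes in $B/\nu$.

Put $B^\square=R_q^\square\otimes_{R_q}B$. Lift $P\to R^\square\to B^\square/\nu$ to an equivariant $\Rl$-algebra map $u:P\to B^\square$, and write $u(\br_0)=\nu z$. Compute the obstruction class for $B^\square/\nu^2\to B^\square/\nu$ in two ways, by Proposition 2.2.1.i and by Lemma 2.2.2. Together with (\ref{sigma}), this gives
\[
e(z)\equiv\pm\sigma_g\pmod\nu.
\]
Replacing $\nu$ by $-\nu$ if necessary, we may take the sign to be positive.

Let $z_0$ be the image of $\Phi_0$ under $\bP\to R\to B^\square/\nu$. Then $e(z-z_0)=0$ modulo $\nu$. By Proposition 2.2.1.ii, $z-z_0\equiv D(\br_0)$ for some $\Rl$-derivation $D:P\to B^\square/\nu$, which we may take equivariant. Subtract from $u(x_i)$ the product of $\nu$ with an equivariant lift of $D(x_i)$. We may then assume $z\equiv z_0\bmod\nu$.

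The coordinates of $u(\br_1)-\nu u(\Phi_1)$ are power series variables for $B^\square$ over $B$. Setting them equal to zero turns $u$ into an equivariant map $\bP\to B$, whose reduction modulo $\nu$ is $\bP\to R\to B/\nu$. Its extension to $\bP[[t]]$ by $t\mapsto\nu$ is therefore surjective. In $B$ we now have
\[
\br_0\equiv\nu\Phi_0\pmod{\nu^2},\qquad\br_1=\nu\Phi_1,\qquad\Phi''\equiv0\pmod\nu.
\]
Divide the two error terms by $\nu^2$ and $\nu$ respectively, and lift the quotients to invariant elements $\Theta_0,\Theta''$ over $\bP[[t]]$. Then $\Psi=(\Phi_0+t\Theta_0,\Phi_1,\Phi''-t\Theta'')$ works. The last assertion holds because $u$ is an $\Rl$-algebra map. $\square$

\subsection{Proofs of Theorems 1.4 and 1.2}

\emph{Proof of Theorem 1.4.} Let $\mathcal{U}$ be as in Theorem 3.1.1, for the data of \S3.3. These data do not involve $q$. The map $\pi$ is a surjective homomorphism of compact groups, so $\pi(\mathcal{U})$ is open and has full measure. By Proposition 3.2.1, the elements $g\in\Omega$ with $(\sigma_g,a_g)\notin\pi(\mathcal{U})$ form a closed set of measure zero. Let $\mathcal{E}$ be the set of primes whose Frobenius class lies in this closed set. Chebotarev's theorem, applied to the finite quotients of $\Gamma^+$, shows that $\mathcal{E}$ has density zero.

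Let $q\notin\mathcal{E}$ be a level raising prime. Choose a Frobenius element $g$ and $\Phi\in\mathcal{U}$ with $\pi(\Phi)=(\sigma_g,a_g)$. The function $\nu$ has no zero on $Y$, so $Y$ maps to the generic fibre of $B$. Proposition 3.3.1 immerses $Y$ in the locus $\br=t\Psi'$, $\Psi''=0$, $t\ne0$. Its points have trivial stabilizers by equivariance, and $\mathrm{pr}_v$ has rank at most $r_v$ by Lemma 2.3.2. Theorem 3.1.1 gives $\dim Y\le l$. $\square$

\emph{Proof of Theorem 1.2.i.} Let $\gamma$ be the number of independent $\Z_p$-extensions of $F$. The closure of the units of $F$ in the local units at $p$ has rank $2d-\gamma$. So $\dim\mathcal{W}_{K^p}=2l+\gamma$, and we must show that a reduced component $\mathscr{Y}\subseteq\mathscr{X}_{\rb}$ as in the statement has dimension at most $l+\gamma$.

The deformation ring with unrestricted determinant is topologically generated by finitely many traces of Frobenius. These are analytic functions on $\mathscr{Y}$. As $\mathscr{Y}$ is reduced, $y\mapsto\rho_y$ is therefore a morphism of rigid spaces. Since $p\nmid n$, we can write $\rho_y=\rho_y^0\otimes\psi_y$ uniquely, with $\rho_y^0\in\mathfrak{X}_q$ and with $\psi_y$ in a $\gamma$-dimensional space of residually trivial characters. These characters are unramified at $q$, because $\mathbf{N}q^f\not\equiv1\bmod p$.

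The weight map has discrete fibres. By Proposition 2.3.1, the map sending $y$ to the Sen polynomials of $\rho_y$ thus has zero-dimensional fibres. Hence so does $y\mapsto(\rho_y^0,\psi_y)$.

Suppose first that we are in case (B) and every $\rho_y^0$ is fixed by $\theta$. Then the Sen polynomials of $\rho_y$ are determined by $\psi_y$ and by the Sen polynomials of $\rho_y^0$ at one place from each conjugate pair. Each of these $d$ polynomials has $n-1$ free coefficients. So $\dim\mathscr{Y}\le l+\gamma$.

Otherwise there is a dense Zariski open subset of $\mathscr{Y}$ on which $\rho_y^0$ is ramified at $q$, the $\delta_{y,v}$ are generic, and in case (B) $\rho_y^0$ is not fixed by $\theta$. Indeed, the first two conditions hold at $x$, and the second is open because the characters $z^a$ and $z^a|z|$ form a discrete closed set. By generic smoothness, this subset contains a smooth affinoid open on which $y\mapsto(\rho_y^0,\psi_y)$ is an immersion. A fibre of $\psi$ then contains a smooth affinoid of dimension at least $\dim\mathscr{Y}-\gamma$, immersed in $\mathfrak{X}_q$. Genericity is unaffected by algebraic characters and by a common twist. So Proposition 2.3.1 allows us to apply Theorem 1.4, which gives $\dim\mathscr{Y}-\gamma\le l$. $\square$

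\emph{Proof of Theorem 1.2.ii.} Since $\rb$ is irreducible, $x$ is cuspidal and does not occur in boundary cohomology. Newton's theorem \cite[Theorem 1.1.6]{Ha17} therefore gives the lower bound. It remains to check that each reduced component $\mathscr{Y}$ through $x$ is unramified at every $v\notin S\cup\{q\}$.

As above, the $\rho_y$ form an analytic family on $\mathscr{Y}$. The automorphic representation of $x$ is unramified and generic at $v$. By local-global compatibility \cite{Va}, $\rho_x$ is unramified at $v$, and no ratio of its Frobenius eigenvalues equals $\mathbf{N}v$. Let $\mathfrak{b}\subset\cO_{\mathscr{Y},x}$ be the ideal generated by the entries of $\rho(\tau_v)-1$, where $\tau_v$ generates pro-$p$ tame inertia. Frobenius multiplies the image of this matrix in $\ad\rho_x\otimes\mathfrak{b}/\fm_x\mathfrak{b}$ by $\mathbf{N}v$, so the image is zero. Hence $\mathfrak{b}=0$. By irreducibility, all of $\mathscr{Y}$ is unramified at $v$, and part i applies. $\square$

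\section{Classical points}

\emph{Proof of Proposition 1.3.} Extend $\rb$ to a homomorphism from the Galois group of $F^+$ to the usual group $\mathcal{G}_n=(\GL_n\times\GL_1)\rtimes\Z/2$. In this proof, lifts have the multiplier of the given automorphic lift and unrestricted determinant.

We first construct a ramified local lift at $q$. Lift the image of Frobenius to an element of $\mathcal{G}_n(\cO)$ with the right multiplier. As in \S3.2, it has an eigenvector $N\in\mathfrak{sl}_n(\cO)$ with $N^2=0$ and eigenvalue congruent to $\mathbf{N}q$. After multiplying by a suitable $T_g(u)$, the eigenvalue is exactly $\mathbf{N}q$. Now send $\tau$ to $1+pN$.

Choose a component of the local lifting space through this lift. The first paragraph of the proof of Proposition 3.3.1 applies to the restriction to $G_q$ of the universal lift on this component. It shows that at any unramified point of the component, the Frobenius of $F_q$ has two eigenvalues with ratio $\mathbf{N}q^2$.

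By \cite[\S5]{BG} there is a global lift, unramified outside $S\cup\{q\}$, which lies on this component at $q$ and on the components of the given lift at $S$. It is automorphic by \cite[Theorem 4.2.1]{BLGGT}. These theorems apply because $p\ge2n+2$, $\zeta_p\notin F$, the restriction of $\rb$ to $F(\zeta_p)$ is absolutely irreducible, and the components at $p$ are potentially diagonalizable. Let $\Pi$ be the resulting cuspidal representation. As $\Pi_q$ is generic, local-global compatibility \cite{Ca} shows that the lift is ramified at $q$. It is crystalline above $p$, so $\Pi$ is unramified there.

Descend $\Pi$ to a definite unitary group which is quasi-split at all finite places \cite{La}, and choose a refinement. On the unitary eigenvariety, the resulting point is a limit of classical points with the same slopes and with weights arbitrarily far from the walls \cite{Ch}. Those which are close enough lift $\rb$ and are ramified at $q$. If the weight is regular enough, they have small slope, and they are crystalline with Frobenius eigenvalues whose valuations differ by more than one. Their base changes to $\GL_n/F$ are cuspidal, since $\rb$ is irreducible. By the small slope theorem \cite[Theorem 2.4.8]{Ha12}, they give the required points.

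Finally let $n\ge3$. Choose $g\in\Gamma^+\smallsetminus\Gamma$ such that $b=-\varepsilon(g)\bmod p$ generates $\mathbf{F}_p^\times$. It acts on $\ad^0\rb$ by $X\mapsto-A'\,{}^tXA'^{-1}$ for some $A'\in\GL_n(k)$. By Lemma 2.1.1, we can replace $A'$ by any matrix with the same determinant without changing $\varepsilon(g)$. Take the direct sum of $\left(\begin{smallmatrix}0&b\\1&0\end{smallmatrix}\right)$ and a diagonal matrix. Then $g^2$ acts as $\Ad\operatorname{diag}(b,b^{-1},1,\dots,1)$. The eigenvalue $b^2$ is simple, and $g$ acts on its eigenline by $-b$. So $\Omega$ is nonempty, and Chebotarev's theorem gives the last claim. $\square$

\subsubsection*{A supersingular example}

Take a non-CM elliptic curve over $\Q$, and a supersingular prime $p\ge7$ for which its mod $p$ representation is surjective. Let $F$ be an abelian CM field of degree $2d\ge8$ which contains an imaginary quadratic field and is unramified over $F^+$ at all finite places. Suppose $p$ and the primes of bad reduction split completely in $F$, and let $S$ be the set of places above them. Let $\rb$ be the restriction to $\Gamma$ of the mod $p$ cohomology of the curve.

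The image of $\rb$ is $\GL_2(\mathbf{F}_p)$, and Chebotarev's theorem shows that $\rb$ is decomposed generic. We have $r_v=2$ for $v|p$ and $r_v\le3$ otherwise, so (\ref{star}) holds with $l=d$. The base change of the curve satisfies the hypotheses of Proposition 1.3, since its weights lie in the Fontaine--Laffaille range.

The level raising primes of case (B) are the inert primes $q$ with $\mathbf{N}q^4\not\equiv1\bmod p$ at which the trace of Frobenius is congruent to $\pm(1+\mathbf{N}q)$. They have positive density. For almost all of them, Theorem 1.2 proves Conjecture 1.1 at every $p$-generic non-critical regular classical point of level supported in $S\cup\{q\}$ whose Galois representation lifts $\rb$ and is ramified at $q$. There are infinitely many such points. None is ordinary, since $\rb$ is irreducible at each place above $p$.

\appendix

\section{Some dimension theory}

Let $A$ be a complete Noetherian local ring. For a point $z$ of an $A$-scheme of finite type, lying over $\mathfrak{p}\subset A$, put
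\[
\delta(z)=\dim A/\mathfrak{p}+\operatorname{trdeg}\big(\kappa(z)/\kappa(\mathfrak{p})\big),
\]
where $\kappa(\cdot)$ denotes the residue field. For a subset $Z$, let $\delta(Z)$ be the supremum of $\delta$ on $Z$.

\textbf{Proposition A.1.} \emph{The function $\delta$ drops strictly under proper specialization. In particular $\delta(\overline Z)=\delta(Z)$ for constructible $Z$.}

\emph{Proof.} The first claim is the dimension formula for the universally catenary ring $A$ \cite[Theorem 15.6]{Ma}. For the second, a constructible set contains the generic points of its closure. $\square$

\textbf{Proposition A.2.} \emph{The tuples $(a_1,\dots,a_i)\in A^i$ whose zero set is at most the closed point form an open set for the $\fm_A$-adic topology.}

\emph{Proof.} Suppose the ideal they generate contains $\fm_A^N$. By Nakayama's lemma, the same holds for any tuple congruent to the given one modulo $\fm_A^{N+1}$. $\square$

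\textbf{Proposition A.3.} \emph{Let $h:Y\to\mathbf{A}^m$ and $h':Z\to\mathbf{A}^m$ be morphisms of rigid spaces over a finite extension of $\Q_p$. Suppose $Y$ is smooth, and $Z$ is a countable union of affinoids of dimension at most $r$. If $h(Y(\overline\Q_p))\subseteq h'(Z(\overline\Q_p))$, then $h$ has rank at most $r$.}

\emph{Proof.} Suppose not. After a linear projection, we may assume that $m=r+1$ and that the image of $h$ contains a nonempty open subset of $K^m$, for some finite $K/\Q_p$.

Stratify each affinoid of $Z$ into finitely many smooth pieces on which $h'$ has constant rank. By the constant rank theorem, each point has a neighbourhood in its stratum which maps into the zero set of a nonzero analytic function on a polydisc. Countably many of these neighbourhoods cover $Z(\overline\Q_p)$, since $Z(K')$ is second countable for each of the countably many finite extensions $K'/K$. Each of the zero sets meets $K^m$ in a set of measure zero. This is a contradiction. $\square$

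\end{document}
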